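# Unipotent varieties of higher height and commuting tuples in a reductive group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group in characteristic $p$. A one-dimensional formal group of height $n$ determines a $G$-variety $\mathcal N$, which for $n=1$ is the unipotent variety. We determine the connected components of $\mathcal N$, for all $G,p,n$, in terms of commuting $n$-tuples in the complex group. We construct a Springer correspondence for each component. For $n=3$ the components are indexed by Chern–Simons invariants. As an application we obtain unipotent infinitesimal subgroups of $G_2,F_4,E_8$ which lie in no proper parabolic subgroup.

## Introduction

**0.1.** Let $G$ be a split connected reductive group over $\mathbf Z$. Let $p$ be a prime and let $k$ be an algebraic closure of $\mathbf F_p$. Let $F$ be a one-dimensional formal group law over $k$ of finite height $n\ge1$. Its Cartier dual $\Gamma$ is a commutative unipotent affine group scheme. A finite-dimensional representation of $\Gamma$ is a vector space with a nilpotent operator $X$, and a tensor product carries the operator $F(X\otimes1,1\otimes X')$. We study the $G_k$-variety
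$$\mathcal N=\mathcal N(G)=\operatorname{Hom}(\Gamma,G_k).$$
For $n=1$ we have $\Gamma=\mathbf Z_p$, and $\mathcal N$ is the unipotent variety. For $n=2$, $\mathcal N$ classifies framed $G$-bundles on a supersingular elliptic curve whose associated vector bundles are unipotent.

In [L23] Lusztig parametrized the unipotent character sheaves by means of unipotent classes in bad characteristic. Behind this is the fact that elements of $p$-power order of $G(\mathbf C)$ reappear in characteristic $p$ as unipotent elements. We show that commuting $n$-tuples reappear in $\mathcal N$, with an effect that is absent for $n=1$. Every unipotent element lies in a Borel subgroup, but for larger $n$ the variety $\mathcal N$ has whole components consisting of homomorphisms which lie in none.

A *$p$-tuple* is a homomorphism $\varphi:\mathbf Z_p^n\to G(\mathbf C)$ with open kernel, that is, a commuting $n$-tuple of elements of $p$-power order. We call $\varphi$ *almost toral* if it maps every direct summand of rank $n-1$ into a torus. A homomorphism into a reductive group is *irreducible* if it factors through no proper parabolic subgroup.

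**Theorem 0.2.** *(a) Let $G$ be semisimple. Reduction from the Lubin–Tate ring (see 2.6) gives a bijection from the conjugacy classes of irreducible almost toral $p$-tuples in $G(\mathbf C)$ to the conjugacy classes of irreducible homomorphisms $\Gamma\to G_k$.*

*(b) Let $G$ be arbitrary, with compact form $G^{cpt}$. The connected components of $\mathcal N$ are in bijection with those connected components of $\operatorname{Hom}(\mathbf Z^n,G^{cpt})$ which contain an almost toral $p$-tuple.*

**Theorem 0.3.** *Let $G$ be quasi-simple and $n\ge3$. Irreducible homomorphisms $\Gamma\to G_k$ exist exactly in the following cases.*

| $n$ | $p$ | type of $G$ | number of classes |
|---|---|---|---|
| $3$ | $2$ | $G_2$ | $1$ |
| $3$ | $2$ | $E_7$ | $2$ |
| $3$ | $3$ | $F_4,\ E_6$ | $2$ |
| $3$ | $5$ | $E_8$ | $4$ |
| $5$ | $2$ | $E_8$ | $1$ |
| any | $2$ | $B_{2^{n-1}-1},\ D_{2^{n-1}}$ | $1$ |

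**Theorem 0.4.** *The connected components $\mathcal N_c$ of $\mathcal N$ are indexed by the conjugacy classes of pairs $c=(L,\Sigma)$, where $L$ is a Levi subgroup of a parabolic subgroup of $G_k$ and $\Sigma$ is an $L$-orbit of irreducible homomorphisms $\Gamma\to L$. Let $W_c$ be the stabilizer of $\Sigma$ in $N_G(L)/L$.*

*(a) $\mathcal N_c$ is irreducible of dimension $\dim G-\dim Z_L$, and has finitely many $G$-orbits.*

*(b) There is a canonical injection $E\mapsto A_E$ from $\operatorname{Irr}(W_c)$ to the set of simple equivariant perverse sheaves on $\mathcal N_c$. Its image contains $IC(\gamma,\bar{\mathbf Q}_l)$ for every orbit $\gamma\subset\mathcal N_c$. Taking supports therefore gives a surjective map $\tau_c:\operatorname{Irr}(W_c)\to\mathcal N_c/G$ with a canonical section.*

The proofs of 0.2 and 0.4 involve no case by case verification. The main step is Proposition 2.5. By invariant theory and purity, the existence of a reduction in height $n$ can be tested at the points of codimension one of the Lubin–Tate space, where the height is at most $1$.

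For $n=3$ and $G$ simply laced, the components that we find are indexed by the roots of $1$ of prime power order in [L23, 3.4]. The groups $W_c$ are the relative Weyl groups of the corresponding series of character sheaves (see 5.1).

**0.5. Earlier work.** For $n=1$, Theorem 0.4 consists of the finiteness theorem of [L76] and the Springer correspondence as in [L84]. For $n=2$ the closest results are those on semistable bundles on elliptic curves in [BN15], [F16], [FGL20]. The spaces $\operatorname{Hom}(\Gamma,G)/G$ are instances of the loop spaces attached to formal groups in [MRT22]. The use of such variants of $G/G$ in representation theory is pursued in [D23].

The passage from height $n$ to commuting $n$-tuples by way of the Lubin–Tate ring is modelled on [HKR00]. Unipotent subgroup schemes lying in no Borel subgroup are known to exist for torsion primes [LMT09]. I do not know of an earlier description of the components of $\mathcal N$ for $n\ge3$. The explicit results for $n=2,3$ use [BFM02]. The argument in 3.3 adapts one found in [RR16], [G18], [BY21], and 3.5 adapts the classical construction of Springer representations by nearby cycles.

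**0.6. Notation.** We fix a split maximal torus $T$ and a faithful representation $V$ of $G$ over $\mathbf Z$. We write $Z_H$, $H_{der}$, $H^0$ for the centre, derived group and identity component of $H$, and $\mathfrak g$ for the Lie algebra of $G$. Sheaves and representations of finite groups have coefficients in $\bar{\mathbf Q}_l$, $l\ne p$. Functors on sheaves are derived, and Tate twists are omitted.

## 1. Deformations

**1.1.** Let $\Lambda=W(k)[[u_1,\dots,u_{n-1}]]$, with maximal ideal $\mathfrak m$, be the base of the universal deformation of $F$ [LT66]. We denote this deformation again by $F$, and its multiplication by $a\in\mathbf Z$ by $[a](x)$.

Let $\Gamma_m$ be the Cartier dual of $F[p^m]$. It is finite flat over $\Lambda$ of order $p^{nm}$, and its representations are the modules over $\Lambda[[x]]/([p^m](x))$. For an Artinian local $\Lambda$-algebra $A$ with residue field $k$ put $\Gamma_A=\varprojlim\Gamma_{m,A}$. Thus $\Gamma=\Gamma_k$.

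Let $Y_m=\operatorname{Hom}(\Gamma_m,G)$. Recording the action of $x$ on $V$ embeds $Y_m$ as a closed subscheme of $\operatorname{End}(V)_\Lambda$. If $p^{nm}\ge\dim V$, then $\mathcal N$ is the reduced closed fibre of $Y_m$.

**1.2.** Let $A$ be a ring and let $\Phi\subset A[x]$ be a multiplicatively closed set of monic polynomials containing $x$. Consider the $A$-flat coalgebra
$$C=\varinjlim_{f\in\Phi}\operatorname{Hom}_A(A[x]/(f),A)\cong A[x][\Phi^{-1}]/A[x].$$
Its comodules are the $A[x]$-modules in which each element is killed by some $f\in\Phi$. Suppose that $C$ is the coordinate ring of a group scheme $\Delta$ whose trivial representation is $A[x]/(x)$. This holds for $\Delta=\Gamma_A$ with $\Phi=\{x^j\}$, and it is preserved by base change. A second example occurs in 3.5. For any $\Delta$-module $M$, Hochschild cohomology satisfies

(a) $H^i(\Delta,M)=0$ for $i\ge2$, and $Z^1(\Delta,M)=M$ compatibly with base change.

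Indeed, $0\to A\to C\xrightarrow{x}C\to0$ is an exact sequence of $A$-flat comodules. Tensoring it with $M$ gives an acyclic resolution of $M$ of length one. A $1$-cocycle is a comodule structure on $M\oplus A$ which makes it an extension of $A$ by $M$. It is given by an arbitrary choice of $x(0,1)\in M$.

**Lemma 1.3.** *(a) The functor of deformations of $\rho\in\mathcal N$ to homomorphisms $\Gamma_A\to G_A$ is pro-represented by a power series ring $R$ over $\Lambda$ in $\dim G$ variables.*

*(b) Suppose that $\rho$ factors through a parabolic subgroup $P$, and let $\delta:P\to\mathbf G_m$ be a smooth homomorphism. Any deformation of $\delta\rho$ over $k[t]/(t^j)$ comes from a deformation of $\rho$ inside $P$.*

*Proof.* Let $A\to A/I$ be a small extension. Since $\Gamma_A$ is affine and $G$ is smooth, a homomorphism over $A/I$ lifts to a morphism of schemes over $A$. As $\Gamma_A$ is flat, its failure to be a homomorphism is a $2$-cocycle of $\Gamma$ in $\mathfrak g_k\otimes I$. This is a coboundary by 1.2(a), so the functor is formally smooth. It commutes with fibre products and has tangent space $Z^1(\Gamma,\mathfrak g_k)=\mathfrak g_k$. Now (a) follows from Schlessinger's criterion.

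In (b) we choose the lifted morphism to have the prescribed composition with $\delta$. The cocycle then takes values in $\operatorname{Lie}(\ker\delta)\otimes I$, and the same argument applies. ∎

In the rest of §1 and in §2, $G$ is semisimple and $d=\dim G$. For a cocharacter $\lambda$, the limit of $\lambda(a)\rho\lambda(a)^{-1}$ as $a\to0$ exists exactly when $\rho$ factors through the parabolic subgroup attached to $\lambda$. By the Hilbert–Mumford criterion, $\rho$ is irreducible if and only if its orbit is closed and its centralizer is finite. The same holds for $p$-tuples. For these, finiteness of the centralizer suffices.

**Lemma 1.4.** *Let $\rho\in Y_m(k)$. If the local ring of $Y_m$ at $\rho$ has dimension at least $n+d$, then $Y_m$ is smooth over $\Lambda$ of relative dimension $d$ at $\rho$, and $\rho$ is irreducible.*

*Proof.* The completed local ring pro-represents a subfunctor of the functor in 1.3(a), so it is a quotient of $R$. As $R$ is a domain of dimension $n+d$, it equals $R$. This gives smoothness. It also shows that every deformation of $\rho$ factors through $\Gamma_m$.

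Suppose that $\rho$ factors through a proper parabolic subgroup $P$. There is a smooth surjection $\delta:P\to\mathbf G_m$, and $\delta\rho$ is trivial because $\Gamma$ is unipotent. Deform $\delta\rho$ over $k[t]/(t^j)$ to the character on which $x$ acts as $t$. For $j>p^{nm}$ we have $[p^m](t)\ne0$, so this character does not factor through $\Gamma_m$. By 1.3(b) it comes from a deformation of $\rho$, a contradiction. ∎

**Lemma 1.5.** *An irreducible $\rho\in\mathcal N$ lifts, for some $m$, to a point of $Y_m(\Lambda)$ whose generic fibre has finite centralizer.*

*Proof.* By 1.3 we can choose compatible lifts $\rho_j$ over $\Lambda_j=\Lambda/\mathfrak m^j$. In the limit they give an operator $X\in\operatorname{End}(V_\Lambda)$. Let $H\subset G_\Lambda$ be the centralizer of $X$. Its closed fibre is finite. Hence the $\mathfrak m$-adic completion of its coordinate ring is the coordinate ring $B$ of a finite group scheme over $\Lambda$. The geometric generic fibre of $\operatorname{Spec}B$ is a finite group, say of order $N$.

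Since $\Gamma$ is commutative, $\rho_j$ factors through $H_{\Lambda_j}$. We obtain a homomorphism
$$B\to\varprojlim_j\Lambda_j[\Gamma_{\Lambda_j}].$$
The target is torsion-free over $\Lambda$, since it embeds in a product of copies of $\Lambda$ by evaluation on the powers of $x$. Let $f$ be in the augmentation ideal of $B$. Its pullback under the $N$-th power map vanishes on the generic fibre. This pullback is therefore $\Lambda$-torsion, and maps to $0$.

Thus $\rho_j^N=1$ for all $j$. If $p^m$ is the $p$-part of $N$, the $\rho_j$ define a point of $\varprojlim Y_m(\Lambda_j)=Y_m(\Lambda)$. The generic fibre of $H$ is finite by semicontinuity of dimension along the identity section. ∎

## 2. The reduction map

**2.1.** Let $K$ be an algebraic closure of $K_0=\operatorname{Frac}\Lambda$. Fix an isomorphism $\varprojlim\Gamma_m(K)\cong\mathbf Z_p^n$ and embeddings of $\bar{\mathbf Q}$ in $K$ and $\mathbf C$. Homomorphisms from a finite group to $G$ have the same conjugacy classes over $\mathbf C$, $\bar{\mathbf Q}$ and $K$. So we may view $p$-tuples, up to conjugacy, as points of $\bigcup_mY_m(K)$. We need two facts.

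(a) *The group $\operatorname{Gal}(K/K_0)$ permutes transitively the direct summands of rank $n-1$ of $\Gamma_m(K)\cong(\mathbf Z/p^m)^n$.*

The series $\psi_m=[p^m](x)/[p^{m-1}](x)$ has constant term $p$. Hence $\Lambda[[x]]/(\psi_m)$ is a regular local ring, finite and free over $\Lambda$. In particular it is a domain. So the points of $F$ of exact order $p^m$ are Galois conjugate. They are the characters of $\Gamma_m(K)$ of order $p^m$, and the summands are their kernels.

(b) *Let $\mathfrak o\supset\Lambda$ be a valuation ring of $K$ whose maximal ideal meets $\Lambda$ in a prime of height at most one. Then $\Gamma_{m,\mathfrak o}\cong\mu_{p^m}^{\,n-1}\times\mathbf Z/p^m$.*

The ring $\mathfrak o$ is strictly henselian. If $p$ is a unit in $\mathfrak o$, both sides are constant. Otherwise the prime is $(p)$, at which $F$ has height $1$. The identity component of $\Gamma_{m,\mathfrak o}$ is then $\mu_{p^m}^{\,n-1}$, with quotient $\mathbf Z/p^m$. The extension splits because $\Gamma_m(\mathfrak o)=\Gamma_m(K)$ is killed by $p^m$.

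**Lemma 2.2.** *Let $\varphi$ be an irreducible $p$-tuple, and let $s_1,\dots,s_n$ be the images of a basis of $\mathbf Z_p^n$.*

*(a) If $s_1,\dots,s_{n-1}\in T$, then $s_n$ normalizes $T$, and every element of $s_nT$ is $T$-conjugate to $s_n$.*

*(b) If $\varphi$ is almost toral, its conjugacy class is unchanged by the action of $SL_n(\mathbf Z_p)$, and by multiplication with a $p$-tuple in $Z_G$.*

*Proof.* The centralizer $\mathfrak z$ of $s_1,\dots,s_{n-1}$ in $\mathfrak g$ is reductive and contains $\operatorname{Lie}T$. The element $s_n$ acts on it without nonzero fixed vectors. An automorphism of finite order of a nonzero semisimple Lie algebra has a nonzero fixed vector. Hence $\mathfrak z$ is abelian, so $\mathfrak z=\operatorname{Lie}T$. Thus $s_n$ normalizes $T$, and $y\mapsto s_n^{-1}ys_ny^{-1}$ is an isogeny of $T$. This proves (a).

By (a), the class of an almost toral $\varphi$ does not change when some $s_i$ is multiplied by a power of $s_j$, $j\neq i$, or by a central element. This gives (b). ∎

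**2.3.** For an irreducible $\varphi\in Y_m(K)$ let $Y_\varphi\subset Y_m$ be the schematic image of the orbit map $G_K\to Y_m$. It is an integral $G$-stable closed subscheme, and does not depend on $m$. The set $Y_\varphi(K)$ is the union of the Galois conjugates of the orbit of $\varphi$. So the generic fibre has dimension $d$. Evaluation at $\varphi$ embeds the ring of invariants $\Lambda[Y_\varphi]^G$ in $K$.

We use geometric reductivity over $\Lambda$ in the following form ([S77]; see also [A14, Theorems 5.3.1, 9.7.5]).

(a) *The map $Y_\varphi\to\operatorname{Spec}\Lambda[Y_\varphi]^G$ is surjective, and disjoint closed $G$-stable subschemes have disjoint images.*

**Lemma 2.4.** *Let $\rho\in Y_\varphi(k)$.*

*(a) $\rho$ is irreducible, and $Y_\varphi$ coincides with $Y_m$ near $\rho$.*

*(b) There is a point of $Y_\varphi(\Lambda)$ lifting $\rho$, and $Y_\varphi(K)$ is the orbit of $\varphi$.*

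*(c) $Y_\varphi(k)$ is the orbit of $\rho$.*

*Proof.* As $\Lambda$ is universally catenary, the dimension formula shows that the local ring of $Y_\varphi$ at $\rho$ has dimension $n+d$. Lemma 1.4 therefore applies. The local ring of $Y_m$ at $\rho$ is then a domain of the same dimension, so the two local rings agree. This proves (a).

By smoothness $\rho$ lifts to a point $s\in Y_\varphi(\Lambda)$. The orbit in $Y_\varphi(K)$ containing $s$ is Galois stable, so it is the only one. This proves (b).

Evaluating at $s$ we get $\Lambda[Y_\varphi]^G=\Lambda$. By (a), all orbits in $Y_\varphi(k)$ are closed. By 2.3(a) there is only one of them. ∎

**Proposition 2.5.** *$Y_\varphi(k)$ is nonempty if and only if $\varphi$ is almost toral.*

*Proof.* Suppose that $\varphi$ is almost toral. Let $f\in\Lambda[Y_\varphi]^G\subset K$. Let $\Lambda'$ be the integral closure of $\Lambda$ in $K_0(f)$, which is a normal noetherian domain. We claim that $f\in\Lambda'$. It suffices to show that $f\in\Lambda'_{\mathfrak p}$ for every prime $\mathfrak p$ of height one.

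Choose a valuation ring $\mathfrak o$ of $K$ dominating $\Lambda'_{\mathfrak p}$. By going down, $\mathfrak p\cap\Lambda$ has height one, so 2.1(b) applies. Choose a basis of $\mathbf Z_p^n$ adapted to the decomposition in 2.1(b), and let $s_1,\dots,s_n$ be its image under $\varphi$.

After conjugation we may assume that $s_1,\dots,s_{n-1}\in T(K)$. Every element of the Weyl group has a representative in $G(\mathbf Z)$. So by 2.2(a) we may also assume that $s_n\in G(\mathbf Z)$. The homomorphism $\mu_{p^m}^{\,n-1}\to T$ extends from $K$ to $\mathfrak o$, as both groups are diagonalizable. By flatness the extension still commutes with $s_n$. We obtain a point of $Y_m(\mathfrak o)$ whose generic fibre is conjugate to $\varphi$. It lies in $Y_\varphi(\mathfrak o)$. Hence $f\in\mathfrak o\cap K_0(f)=\Lambda'_{\mathfrak p}$, proving the claim.

Thus $\Lambda[Y_\varphi]^G$ is integral over $\Lambda$. By 2.3(a), $Y_\varphi\to\operatorname{Spec}\Lambda$ is surjective, so $Y_\varphi(k)\ne\emptyset$.

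Conversely, suppose that $Y_\varphi(k)\ne\emptyset$. By 2.4(b) we may assume that $\varphi$ is the generic fibre of some $s\in Y_m(\Lambda)$. Let $\mathfrak o$ be a valuation ring of $K$ dominating $\Lambda_{(p)}$. Consider the restriction of $s$ to $\mu=\mu_{p^m}^{\,n-1}\subset\Gamma_{m,\mathfrak o}$. We use the fact that the fixed point scheme of a diagonalizable group acting on a smooth scheme is smooth [CGP15, A.8.10].

Over the residue field of $\mathfrak o$ the image of $\mu$ is connected, so it lies in the identity component $H$ of its centralizer, which is smooth. Being central in $H$, it lies in a Cartan subgroup of $H$. The latter is the product of a torus and a unipotent group, so the image lies in a torus.

Hence the scheme of $\mu$-fixed points on the flag scheme of $G_{\mathfrak o}$ has nonempty closed fibre. It is smooth, so it has an $\mathfrak o$-point. Therefore the finite group $\varphi(\mu(K))$ lies in a Borel subgroup of $G_K$, hence in a torus. Since $s$ is defined over $\Lambda$, 2.1(a) gives the same conclusion for every direct summand of rank $n-1$. ∎

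**2.6.** We prove Theorem 0.2(a). To an irreducible almost toral $\varphi$ we attach $Y_\varphi(k)$. By 2.5 and 2.4 this is a single orbit of irreducible homomorphisms.

For large $m$ this orbit determines $Y_\varphi$, as the unique irreducible component of $Y_m$ containing it. By 2.4(b) it then determines the class of $\varphi$. So our map is injective. It is surjective by 1.5 and 2.5. It is compatible with isomorphisms of split groups over $\mathbf Z$.

## 3. Definition of the maps $\tau_c$

**3.1.** In this section $G$ is reductive and, until 3.5, all groups are over $k$. Let $P=L\ltimes U$ be a parabolic subgroup and put $Z=Z_L^0$. As $\Gamma$ is unipotent, $\mathcal N(L)=\mathcal N(L_{der})$. Let $\Sigma\subset\mathcal N(L)$ be an orbit of irreducible homomorphisms, and put $c=(L,\Sigma)$. By 2.4 and 2.6, $\Sigma$ is open and closed in $\mathcal N(L)$ and has dimension $\dim L_{der}$.

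Let $\mathcal N_P$ be the scheme of homomorphisms $\Gamma\to P$ whose projection to $L$ lies in $\Sigma$. The group $U$ has a filtration by normal subgroups $U_i$ of $P$ whose quotients $M_i=U_i/U_{i+1}$ are linear representations of $P/U$. By 1.2(a), over any $k$-algebra $A$ a homomorphism $\Gamma_A\to P/U_i$ lifts to $P/U_{i+1}$, and the lifts form a torsor under $M_i\otimes A$. Hence

(a) $\mathcal N_P\to\Sigma$ is an iterated affine space bundle of relative dimension $\dim U$.

The same holds with $U$ replaced by $U\cap U'$, where $L\ltimes U'$ is another parabolic subgroup.

Thus $\tilde{\mathcal N}=G\times^P\mathcal N_P$ is smooth and irreducible of dimension $e=\dim G-\dim Z$. The natural map $\pi:\tilde{\mathcal N}\to\mathcal N$ is proper. Let $\mathcal N_c$ be the connected component of $\mathcal N$ containing its image. Put $\mathcal K=\pi_*\bar{\mathbf Q}_l[e]$.

**Lemma 3.2.** *(a) Let $(P',L',\Sigma')$ be a second such triple. If $\mathcal N_P$ meets $\mathcal N_{P'}$, then $P,P'$ have a common Levi subgroup, and $(L,\Sigma)$, $(L',\Sigma')$ are conjugate.*

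*(b) $\pi$ is semismall, $\mathcal K$ is a semisimple perverse sheaf, and $\dim\operatorname{End}(\mathcal K)\le|W_c|$.*

*Proof.* A common point $\rho$ factors through the smooth group $P\cap P'$. The images of this group in $P/U$ and $P'/U'$ are parabolic. By irreducibility they are the whole groups. So the Levi subgroups of $P,P'$ containing a given maximal torus of $P\cap P'$ are equal, say to $L''$. We have $P\cap P'=L''\ltimes(U\cap U')$. Let $\Sigma''$ be the orbit of the projection of $\rho$ to $L''$. Both pairs are conjugate to $(L'',\Sigma'')$. This proves (a).

Partition $St=\tilde{\mathcal N}\times_{\mathcal N}\tilde{\mathcal N}$ according to the relative position of the two parabolic subgroups. By the argument for (a), each nonempty piece corresponds to a pair $(P,wPw^{-1})$ with $w\in W_c$. Put $U_w=U\cap wUw^{-1}$. By 3.1(a) the piece is irreducible of dimension
$$(\dim G-\dim L-\dim U_w)+(\dim\Sigma+\dim U_w)=e.$$
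So $\pi$ is semismall and $\mathcal K$ is perverse. It is semisimple by the decomposition theorem. Finally, $\operatorname{End}(\mathcal K)$ is the Borel–Moore homology of $St$ in degree $2e$, whose dimension is the number of pieces. ∎

**Lemma 3.3.** *We have $D^b_G(\mathcal N)=D_1\oplus D_2$, where $D_1$ is generated by the simple summands of $\mathcal K$ and $D_2$ by the other simple equivariant perverse sheaves.*

*Proof.* Let $P^-$ be opposite to $P^+=P$ with respect to $L$, and let $\mathcal K^\pm$ be the corresponding complexes. Consider the maps $\iota^\pm:\mathcal N_{P^\pm}\to\mathcal N$ and $q^\pm:\mathcal N_{P^\pm}\to\Sigma$. For a cocharacter defining $P$ and $L$, the fixed locus in $\mathcal N$ is $\mathcal N(L)$. The attracting and repelling loci of its component $\Sigma$ are the $\mathcal N_{P^\pm}$.

Let $A$ be a simple equivariant perverse sheaf. Braden's theorem [B03], applied inside $\operatorname{End}(V)$, says that $q^+_*\iota^{+!}A\cong q^-_!\iota^{-*}A$. Let $R\in D^b_L(\Sigma)$ be this complex shifted by $-\dim\Sigma$. Adjunction, together with 3.1(a) and the equality $e=2\dim U+\dim\Sigma$, gives
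$$\operatorname{Hom}^i_G(\mathcal K^+,A)=\operatorname{Hom}^i_L(\bar{\mathbf Q}_l,R),\qquad
\operatorname{Hom}^i_G(A,\mathcal K^-)=\operatorname{Hom}^i_L(R,\bar{\mathbf Q}_l).$$

The reduced stabilizer in $L$ of a point of $\Sigma$ has identity component $Z$, which is central. Hence $D^b_L(\Sigma)$ is a direct sum of subcategories indexed by the irreducible equivariant local systems. Let $R_0$ be the component of $R$ belonging to the constant one.

If $R_0=0$, all the groups above vanish. Otherwise let $a\le b$ be the extreme degrees in which $R_0$ has cohomology. Then $\operatorname{Hom}^a(\mathcal K^+,A)\ne0$ and $\operatorname{Hom}^{-b}(A,\mathcal K^-)\ne0$. Since $A$ and $\mathcal K^\pm$ are perverse, this forces $a=b=0$. So $A$ is a summand of both $\mathcal K^+$ and $\mathcal K^-$.

It follows that $\mathcal K^+$ and $\mathcal K^-$ have the same simple summands. Any other $A$ is orthogonal to these summands, in both directions and in all degrees. ∎

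**3.4.** The constant sheaf on $\mathcal N_c$ is indecomposable and has a nonzero map to $\mathcal K[-e]$. So it lies in $D_1$. Let $j:\gamma\to\mathcal N_c$ be the inclusion of an orbit. The complex $j_*\bar{\mathbf Q}_l$ is indecomposable, since its endomorphism ring is $H^0(\gamma)$. It receives a nonzero map from the constant sheaf, so it also lies in $D_1$. Now $IC(\gamma,\bar{\mathbf Q}_l)$ is a constituent of its perverse cohomology. Therefore

(a) *$IC(\gamma,\bar{\mathbf Q}_l)$ is a summand of $\mathcal K$ for every orbit $\gamma\subset\mathcal N_c$.*

In particular there are finitely many orbits, and $\pi$ maps onto $\mathcal N_c$. As $\pi$ is semismall, $\mathcal N_c$ is irreducible of dimension $e$.

Any $\rho\in\mathcal N$ has irreducible projection to the Levi quotient of a parabolic subgroup which is minimal among those containing $\rho(\Gamma)$. So every component is some $\mathcal N_c$. By the surjectivity of $\pi$ and 3.2(a), the component determines $c$ up to conjugacy. This proves Theorem 0.4 apart from (b).

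**3.5.** We now determine $\operatorname{End}(\mathcal K)$. Let $O=k[[t]]$, and let $\kappa$ be an algebraic closure of $k((t))$. The elements $t_a=[a](t)$, $a\in\mathbf Z$, are distinct. Let $\Phi$ consist of the products of the polynomials $x-t_a$.

For $f,g\in\Phi$, multiplication by $F(x_1,x_2)$ on $O[x_1,x_2]/(f(x_1),g(x_2))$ is triangular with diagonal entries among the $t_a$. The same holds for $[-1](x)$ on $O[x]/(f)$. So $F$ makes the coalgebra of 1.2 into the coordinate ring of a commutative group scheme $\Delta$ over $O$. This ring is free over $O$, and $\Delta_k=\Gamma$.

There is a natural map $r:\Delta\to\Gamma\times_kO$, and a character $\theta:\Delta\to\mathbf G_m$ on which $x$ acts as $t$. Over $\kappa$, the generalized eigenspaces of $x$ grade every representation by $\mathbf Z$, compatibly with tensor products. This defines $\epsilon:\mathbf G_m\to\Delta_\kappa$ with $\theta\epsilon=\mathrm{id}$ and $r\epsilon=1$.

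Let $\nu$ be a cocharacter of $Z$ whose centralizer is $L$. Let $\mathcal N_{P,\nu}$ be the $O$-scheme of homomorphisms $\Delta\to P$ whose projection to $L$ is $(\sigma r)\cdot(\nu\theta)$ with $\sigma\in\Sigma$. As in 3.1, it is smooth over $O$ with closed fibre $\mathcal N_P$.

It is also a closed subscheme of $\operatorname{End}(V)_O$. Indeed, a $P$-stable filtration of $V$ shows that the operator $x$ satisfies a fixed polynomial in $\Phi$. The remaining conditions are closed because $O[\Delta]$ is free. So the map
$$\pi_\nu:G\times^P\mathcal N_{P,\nu}\to\operatorname{End}(V)_O$$
is proper, has smooth source, and specializes to $\pi$.

Let $\rho\in\mathcal N_{P,\nu}(\kappa)$. The cocharacter $\rho\epsilon$ projects to $\nu$, so it equals $u\nu u^{-1}$ for a unique $u\in U(\kappa)$. Since $\rho$ commutes with $\rho\epsilon$, it factors through $uLu^{-1}$. Thus on $\kappa$-points the source of $\pi_\nu$ is $G\times^L\Sigma$. Moreover $\pi_\nu$ is injective on these points, because $\rho$ determines $\rho\epsilon$. Its image is the $G$-orbit $\Omega_\nu$ of $\omega=(\sigma r)(\nu\theta)$, for any fixed $\sigma\in\Sigma$.

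The nearby cycle functor $\Psi$ commutes with proper direct images, and takes the constant sheaf of a smooth $O$-scheme to the constant sheaf. We obtain an isomorphism of equivariant complexes
$$\beta_\nu:\Psi(\bar{\mathbf Q}_{l,\Omega_\nu})[e]\xrightarrow{\sim}\mathcal K .$$
For $w\in W_c$ we have $\Omega_{w\nu}=\Omega_\nu$. Hence $\beta_{w\nu}\beta_\nu^{-1}$ is an automorphism of $\mathcal K$.

**3.6.** The algebra $\operatorname{End}(\mathcal K)$ acts on $H^*_G(\tilde{\mathcal N})=H^*_L(\Sigma)=S$, where $S$ is the symmetric algebra of $X^*(Z)\otimes\bar{\mathbf Q}_l$. This algebra is generated by the Chern classes of the line bundles attached to the characters $\chi$ of $L$. The reduced stabilizer of $\omega$ has identity component $Z$, so we also have $H^*_G(\Omega_\nu)=S$.

Compose the natural map from $H^*_G(\Omega_\nu)$ to the cohomology of the nearby cycles with $\beta_\nu$ or $\beta_{w\nu}$. In both cases we get the specialization map of a smooth family. It is a ring homomorphism $S\to S$ compatible with Chern classes.

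For $\pi_\nu$, the point over $\omega$ is $(1,\sigma)$, and $Z$ acts by $\chi$ on the fibre of the line bundle there. For $\pi_{w\nu}$, the point is $(\dot w^{-1},\dot w\sigma)$, where $\dot w$ represents $w$, and $Z$ acts by $w^{-1}\chi$. So the two maps are $1$ and $w$. Hence $\beta_{w\nu}\beta_\nu^{-1}$ acts on $S$ as $w$.

The elements of $W_c$ are distinct automorphisms of the domain $S$, so they are linearly independent. By 3.2(b), the action on $S$ therefore identifies $\operatorname{End}(\mathcal K)$ with $\bar{\mathbf Q}_l[W_c]$. Thus
$$\mathcal K=\bigoplus_{E\in\operatorname{Irr}(W_c)}E\otimes A_E$$
with pairwise non-isomorphic simple $A_E$. We define $\tau_c(E)$ to be the open orbit in the support of $A_E$. Together with 3.4(a), this proves Theorem 0.4(b).

## 4. Examples

**4.1.** We first prove Theorem 0.2(b). By 0.4, and 0.2(a) applied to the groups $L_{der}$, the components of $\mathcal N$ correspond to the conjugacy classes of pairs $(L,\varphi)$. Here $L$ is a Levi subgroup of $G(\mathbf C)$ and $\varphi$ is an irreducible almost toral $p$-tuple in $L_{der}$.

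Let $\varphi$ be a commuting $n$-tuple in $G^{cpt}$, and let $S_\varphi$ be a maximal torus of its centralizer. By [BFM02, §2], the component of $\varphi$ consists of the conjugates of the tuples $z\varphi$ with $z\in S_\varphi^{\,n}$.

Suppose that $\varphi$ is an almost toral $p$-tuple, and let $L$ be the centralizer of $S_\varphi$. Then $\varphi$ is irreducible in $L$. It is also almost toral in $L$. Indeed, the centralizer of a toral subgroup of the image has maximal rank, so it has a maximal torus containing $S_\varphi$. This torus lies in $L$ and contains the subgroup.

Multiplying by a $p$-tuple in $S_\varphi$, we can move $\varphi$ into $L_{der}$. By 2.2(b) the resulting class in $L_{der}$ is independent of the multiplier. So the pairs $(L,\varphi)$ correspond bijectively to the components in 0.2(b). ∎

The argument also shows that every component of $\operatorname{Hom}(\mathbf Z^n,G^{cpt})$ contains a tuple of elements of finite order.

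**4.2.** Let $G$ be semisimple. For $n=1$ there is one component. For $n=2$ every $p$-tuple is almost toral. By [BFM02, Theorem 1.3.1], the components of the space of commuting pairs are indexed by $\pi_1(G)$, through the commutator of lifts to the simply connected cover. This commutator is bimultiplicative. So the components of $\mathcal N$ are indexed by the $p$-primary part of $\pi_1(G)$.

Now let $n\ge3$. Any two members of an almost toral tuple lie in a torus. So such a $p$-tuple lifts to an almost toral $p$-tuple in the simply connected cover. If it is irreducible, the lift is unique up to conjugacy by 2.2(b). Hence the classification depends only on the root system. We assume from now on that $G$ is quasi-simple.

**4.3. The case $n=3$.** Take $G$ simply connected. Then every commuting pair in $G^{cpt}$ is toral, so every $p$-tuple is almost toral. Let $g_a$ be the coroot integers attached to the nodes of the extended Dynkin diagram. We recall [BFM02, Theorems 1.4.1, 1.8.1].

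(a) *The Chern–Simons invariant is a bijection from the components of $\operatorname{Hom}(\mathbf Z^3,G^{cpt})$ to the elements of $\mathbf R/\mathbf Z$ whose order $m$ divides some $g_a$. On a component of order $m$, centralizers have rank $\#\{a:m\mid g_a\}-1$.*

For a triple generating a finite group $A$, the invariant is obtained by evaluating a class in $H^3(A,\mathbf R/\mathbf Z)$. So its $p$-primary part is the invariant of the $p$-part of the triple. Hence a component contains a $p$-tuple if and only if $m$ is a power of $p$. Applying $y\mapsto e^{2\pi iy}$, we obtain:

(b) *The components of $\mathcal N$ are indexed by the $p^b$-th roots of $1$, where $p^b$ is the largest power of $p$ dividing a coroot integer.*

The irreducible triples occur when $m$ divides exactly one $g_a$. This happens for $m=2$ in $G_2,B_3,D_4$, for $m=3$ in $F_4,E_6$, for $m=4$ in $E_7$, and for $m=5,6$ in $E_8$. This proves 0.3 for $n=3$.

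At most one simple factor of a Levi subgroup is not of type $A$. So in a pair $(L,\Sigma)$ the group $L_{der}$ is trivial or is one of those just listed, and its type determines $L$ up to conjugacy. Summing the numbers in 0.3 over these $L$, with $1$ for $L=T$, already gives $p^b$. So $N_G(L)$ fixes each $\Sigma$, and $W_c=N_G(L)/L$. For $E_8$ the result is as follows.

| $p$ | order of the root of $1$ | components | $L_{der}$ | $W_c$ | $\dim\mathcal N_c$ |
|---|---|---|---|---|---|
| any | $1$ | $1$ | $1$ | $E_8$ | $240$ |
| $2$ | $2$ | $1$ | $D_4$ | $F_4$ | $244$ |
| $2$ | $4$ | $2$ | $E_7$ | $A_1$ | $247$ |
| $3$ | $3$ | $2$ | $E_6$ | $G_2$ | $246$ |
| $5$ | $5$ | $4$ | $E_8$ | $1$ | $248$ |

**4.4. Classical types, $n\ge4$.** Finite abelian subgroups of $SL_N(\mathbf C)$ and $Sp_{2N}(\mathbf C)$ are toral, so these groups have no irreducible $p$-tuples.

A $p$-tuple in $SO_N(\mathbf C)$ is irreducible exactly when $\mathbf C^N$ is a sum of distinct characters of order at most $2$. If the tuple is almost toral, the set of these characters is stable under $SL_n(\mathbf Z_p)$ by 2.2(b). So $p=2$, and the set consists either of all $2^n$ such characters or of the $2^n-1$ nontrivial ones.

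Conversely, both representations have determinant $1$. On a summand of rank $n-1$ each nontrivial character which occurs has multiplicity two, so both are almost toral. Each gives a single $SO_N$-class, since its centralizer in $O_N$ contains a reflection.

**4.5. Exceptional types, $n\ge4$.** Let $\varphi$ be irreducible and almost toral, with $n\geq 2$ for the moment. By 2.2(b), the multiplicity in $\mathfrak g$ of a character of $\mathbf Z_p^n$ of order $p^i$ is a number $m_i$ depending only on $i$. Also $m_0=0$. Thus
$$\dim G=(p^n-1)\sum_{i\ge1}m_i\,p^{(i-1)n}.\tag{a}$$
For $n\ge4$, the values of $p^n-1$ not exceeding $248$ are $15,31,63,80,127,242$. The dimensions of the exceptional groups are $14,52,78,133,248$. So (a) forces $G=E_8$, $p=2$, $n=5$ and $m_1=8$. The image of $\varphi$ is then $(\mathbf Z/2)^5$, and its nontrivial elements have trace $-8$ on $\mathfrak g$.

We show that there is exactly one such class. Identify $T[2]$ with $Q/2Q$, where $Q$ is the $E_8$ lattice, and put $q(v)=(v,v)/2\bmod2$. A nontrivial element has trace $-8$ if $q=0$ and $24$ if $q=1$.

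We may thus assume that $s_1,\dots,s_4$ form a basis of a maximal totally singular subspace of $T[2]$. The Weyl group maps onto $O(q)$, so by Witt's theorem all such bases are conjugate. By 2.2(a) and its proof, $s_5$ acts on $T$ by inversion and is unique up to $T$-conjugacy. This proves uniqueness.

Conversely, take such a basis, and let $s_5$ be a Chevalley involution inverting $T$. All elements of $s_5T$ have trace $-8$. Hence so do all $31$ nontrivial elements of $A=\langle s_1,\dots,s_5\rangle$. It follows that $\mathfrak g^A=0$, and that $\dim\mathfrak g^M=8$ for each subgroup $M$ of index $2$. An element of $A-M$ acts on $\mathfrak g^M$ as $-1$, so $\mathfrak g^M$ is abelian. Thus $M$ centralizes a maximal torus, and so lies in it. The tuple is therefore irreducible and almost toral. This completes the proof of Theorem 0.3.

**4.6.** Theorems 0.3 and 0.4 show that for $n\ge4$ the variety $\mathcal N$ is connected except in the following cases. In each of them $p=2$ and there are exactly two components.

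- $G$ is of type $B_r$ with $r\ge2^{n-1}-1$.
- $G$ is of type $D_r$ with $r\ge2^{n-1}$.
- $G$ is of type $E_8$ and $n=5$.

**Corollary 4.7.** *Let $(G,p,n)$ be one of*
$$(G_2,2,3),\quad(F_4,3,3),\quad(E_8,5,3),\quad(E_8,2,5).$$
*Then the Cartier dual $\Gamma_{1,k}$ of $F[p]$, a unipotent infinitesimal group scheme of order $p^n$, embeds in $G_k$ as a subgroup which has finite centralizer and lies in no proper parabolic subgroup. The operator $x$ acts on $\mathfrak g_k$ with $2,2,2,8$ Jordan blocks respectively, all of size $p^n-1$.*

*Proof.* Take $\varphi$ as provided by 4.3 or 4.5. In 4.5(a) the sum equals $2,2,2,8$ respectively, which is less than $p^n$. So only characters of order $p$ occur in $\mathfrak g$. As $G$ is adjoint, $\varphi\in Y_1(K)$.

Choose a point of $Y_\varphi(\Lambda)$. It makes $\mathfrak g_\Lambda$ into a module over the regular local ring $\Lambda[[x]]/(\psi_1)$. This module is free over $\Lambda$, hence maximal Cohen–Macaulay, hence free. Reduction modulo $\mathfrak m$ gives the Jordan blocks.

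On a representation of a proper quotient of $\Gamma_{1,k}$ we have $x^{p^{n-1}}=0$. Since $p^{n-1}<p^n-1$, our homomorphism is an embedding. It is irreducible by 2.4. ∎

The generic fibres here are the Jordan subgroups $2^3\subset G_2$, $3^3\subset F_4$, $5^3\subset E_8$, $2^5\subset E_8$ of Alekseevskii [Al74].

## 5. Complements

**5.1.** Let $G$ be quasi-simple and simply laced, and let $n=3$. The coroot integers are then the coefficients of the highest root, together with $1$. In [L23, 3.4] the unipotent character sheaves attached to the regular stratum are matched with the roots of $1$ whose order is at most the largest of these integers. By 4.3(b), those roots whose order is a power of $p$ also index the components of $\mathcal N$.

The agreement extends to whole series. Consider the unipotent cuspidal character sheaves of a Levi subgroup $L$ in characteristic $p$ which are supported, modulo the centre, on the closure of the regular unipotent class. By [L23, §2, 3.2] their number is:

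- $1$ for a torus;
- $1$ for $D_4$ with $p=2$;
- $2$ for $E_6$ with $p=3$;
- $2$ for $E_7$ with $p=2$;
- $4$ for $E_8$ with $p=5$;
- $0$ in all other cases.

These are exactly the numbers of irreducible orbits in $\mathcal N(L)$. The series of character sheaves induced from any one of these cuspidal objects is indexed by $\operatorname{Irr}(N_G(L)/L)=\operatorname{Irr}(W_c)$. After matching the two finite sets for each $L$, the maps $\tau_c$ therefore give a surjection from the union of these series onto $\mathcal N/G$.

This comparison rests on the two lists. I have no direct construction of the matching.

**5.2.** In type $D_{2^{n-1}}$, with $p=2$ and $n\ge3$, the irreducible homomorphism can be written down. This gives a check on 2.5.

Let $g$ be the Weierstrass polynomial of $[2](x)$, of degree $2^n$. Put $M=\Lambda[x]/(g)$, and let $\ell:M\to\Lambda$ be the coefficient of $x^{2^n-1}$. Modulo $2$, $g$ is a polynomial in $x^2$. So $q(f)=\ell(f^2)/2$ is a quadratic form over $\Lambda$, and its bilinear form $\ell(ff')$ is perfect. Over $K$, the module $M$ is an orthogonal sum of the $2^n$ characters of $\Gamma_1$. Hence $\Gamma_1$ maps to $SO(q)$.

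The invariants in $M\otimes k$ are spanned by $h=g/x$. We have $h^2=h(0)h$, and $h(0)$ is twice a unit. So $q(h)$ is a unit. A nonzero $\Gamma$-stable subspace of $M\otimes k$ contains $h$, so it is not totally singular. Thus the homomorphism is irreducible.

**5.3.** Two questions are not settled here. The first is to describe explicitly the image of the section of $\tau_c$ in $\operatorname{Irr}(W_c)$. The second is to classify the equivariant local systems whose intersection complexes do not occur in any $\mathcal K$. For $n=1$ the latter is the subject of the generalized Springer correspondence [L84].
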